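\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\D{\partial}
\def\eps{\varepsilon}
\def\bH{\mathbf{H}}
\def\bM{\mathbf{M}}
\def\bX{\mathbf{X}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\one{\mathbf{1}}
\def\div{\operatorname{div}}
\def\rot{\operatorname{curl}}
\def\sgn{\operatorname{sgn}}
\def\av#1{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf On the ferromagnetism equations with moving N\'eel walls}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We derive the law of motion of N\'eel walls from the Landau--Lifshitz
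equations. The sample is a soft ferromagnetic strip of thickness $h$,
the stray field is not approximated, and the exchange coefficient
$\eps^2$ tends to zero with $\eps^2\ll h\ll\eps$. We prove that the
walls move on the time scale $\eps^{-2}$, according to an explicit
gradient system which does not involve the thickness. This holds for
every weak solution issued from data of almost minimal energy, up to
the first collision. Walls of alternating polarities never collide,
and they persist for all times.
\end{abstract}

\section{Introduction}

A ferromagnet is usually divided into domains, where the magnetization
is nearly uniform, and the domains are separated by thin layers called
walls. Most changes of magnetic state occur through the displacement
of these walls. To compute their speed was already one of the aims of
Landau and Lifshitz in 1935 \cite{LL}. For a soft material, that is
without crystalline anisotropy, occupying a region $\Omega$, their
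equations for the magnetic moment $u(t,\cdot):\Omega\to S^2$ are
\begin{equation}\label{LL}
\begin{gathered}
\D_t u=u\wedge F-\alpha\,u\wedge(u\wedge F),\qquad
F:=\eps^2\Delta u+H\quad\text{in }\Omega,\\
\D_{\bf n}u=0\quad\text{on }\D\Omega .
\end{gathered}
\end{equation}
The damping $\alpha>0$ is fixed. The stray field $H=H(u)$ solves, in
the whole space,
\begin{equation}\label{H}
\rot H=0,\qquad \div(H+\overline u)=0,
\end{equation}
where $\overline u$ equals $u$ in $\Omega$ and vanishes elsewhere.

Gu\`es and Sueur \cite{GS} studied internal layers for
\eqref{LL}--\eqref{H} as $\eps\to0$, in a fixed smooth body and with
$\alpha=1$. On a time interval independent of $\eps$, they constructed
solutions which have a large amplitude layer along a hypersurface and
which converge to a discontinuous solution of the system without
exchange. In their description the hypersurface is at rest. One would
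like to know whether a layer can last, and how it moves.

In a bulk body walls are not needed to close the magnetic flux.
Sz\'ekelyhidi and Ziener \cite{SZ} have shown that any smooth body
carries a magnetization without stray field which is $C^1$ outside
finitely many boundary points. In a thin film the stray field does
sustain walls. These are the N\'eel walls, made of a narrow core and
of logarithmic tails which extend over the whole sample
\cite{Me,DKMO}. Ignat and Moser \cite{IM} computed the interaction
energy of several such walls in a reduced one-dimensional model, and
presented this as a step towards an effective law of motion. The
dynamical results that we know of concern a single wall, namely
travelling waves \cite{CMO}, time-periodic motions \cite{Hu} and
stability \cite{CMMP}, or else compactness of the flow in a thin-film
limit \cite{CIM}. To our knowledge the law of motion of interacting
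N\'eel walls has not been derived, even from a reduced model. We
obtain it here directly from \eqref{LL}--\eqref{H}.

We take for $\Omega$ the strip
$\{|x_1|<1,\ x_2\in\R,\ |x_3|<h/2\}$ and we consider solutions which
are independent of $x_2$. We write $(x,z)=(x_1,x_3)$ and
$$
I:=\,]-1,1[,\qquad \omega:=I\times\,]-h/2,h/2[ .
$$
Thus $u$ is a map from $\omega$ to $S^2$, the field $H=(H_1,0,H_3)$
belongs to $L^2(\R^2)$, and the energy per unit length is
$$
E(u):=\frac{\eps^2}{2}\int_\omega|\nabla u|^2+\frac12\int_{\R^2}|H|^2 .
$$
A \emph{weak solution} is a map $u\in L^\infty(\R_+;H^1(\omega;S^2))$,
with $\D_tu\in L^2(\R_+\times\omega)$, which satisfies the Gilbert
form of \eqref{LL},
$$
\alpha\,\D_tu-u\wedge\D_tu
=(1+\alpha^2)\big(\eps^2(\Delta u+|\nabla u|^2u)+H-(u\cdot H)u\big),
$$
against all test functions in $H^1\cap L^\infty(\omega)$, and also the
inequality
$$
E(u(t))+\frac{\alpha}{1+\alpha^2}\int_0^t\!\!\int_\omega|\D_tu|^2
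\le E(u(0)),\qquad t\ge0 .
$$
The usual construction \cite{AS,CF} provides one for any datum in
$H^1(\omega;S^2)$.

The thickness $h=h(\eps)$ is assumed to satisfy
\begin{equation}\label{regime}
\eps^2/h\to0,\qquad h/\eps\to0\qquad\text{as }\eps\to0 .
\end{equation}
We define a large parameter $L$ and the width $\delta$ of the cores by
$$
Le^{L}=\frac{h}{2\eps^2},\qquad \delta:=e^{-L}.
$$
We denote by $\av v(x)$ the mean value of $v(x,\cdot)$ across the
thickness, and we always set $m:=\av u$.

Fix an integer $N\ge1$ and \emph{polarities}
$d_1,\dots,d_N\in\{\pm1\}$. Let
$$
\cD:=\{a\in\R^N:\ -1<a_1<\dots<a_N<1\},\qquad
\chi_a(x):=\prod_{n=1}^N\sgn(x-a_n).
$$
The discontinuous magnetization $\chi_ae_2$ has no stray field, so it
is a stationary solution of the system without exchange. We say that
$u$ \emph{has walls at} $b\in\cD$ if
$$
m_2(b_n)=0,\qquad d_n\,m_1(b_n)>0\qquad(1\le n\le N),
$$
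and if $\chi_bm_2>0$ at the midpoints of the $N+1$ components of
$I\setminus\{b_1,\dots,b_N\}$. The law of motion is the system
\begin{equation}\label{ODE}
\frac{da_n}{ds}=-\frac{a_n}{1-a_n^2}
-\sum_{k\ne n}\frac{d_kd_n}{a_n-a_k}\sqrt{\frac{1-a_k^2}{1-a_n^2}},
\qquad s:=\frac{1+\alpha^2}{\alpha}\,\eps^2t .
\end{equation}
From now on solutions are regarded as functions of the slow time $s$.

\begin{theorem}\label{main}
Assume \eqref{regime}. Let $a^0\in\cD$ and let $a:[0,S^*[\,\to\cD$ be
the maximal solution of \eqref{ODE} with $a(0)=a^0$. Let $u^\eps$ be
weak solutions of \eqref{LL}--\eqref{H} whose initial data have walls
at points $b^\eps\to a^0$ and satisfy, for some constant $C_0$,
\begin{equation}\label{data}
E(u^\eps(0))\le\frac{h^2}{2L^2}\Big(\frac{\pi N}{2}\,L+C_0\Big).
\end{equation}
Then for every $S<S^*$,
$$
\lim_{\eps\to0}\ \sup_{0\le s\le S}\
\frac1h\int_\omega\big|u^\eps(s)-\chi_{a(s)}e_2\big|^2=0 .
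$$
\end{theorem}

Such data exist for all $a^0$ and all polarities (Lemma
\ref{exist}). The right side of \eqref{data} is, up to the value of
$C_0$, the least energy compatible with the walls (Lemma \ref{lower}).
The data need not have the optimal shape: their excess energy may be
of the same order as the interaction energy which drives the motion.

According to \eqref{ODE}, the edges of the strip repel the walls,
walls of the same polarity attract each other, and walls of opposite
polarities repel each other. When the polarities alternate we obtain a
statement without any restriction on time.

\begin{theorem}\label{global}
Assume in addition that $d_{n+1}=-d_n$ for all $n<N$. Then
$S^*=\infty$. Moreover there is a compact set $K\subset\cD$ such that,
for $\eps$ small enough and for all $s\ge0$, the map $u^\eps(s)$ has
walls at a point of $K$. If $N=1$, the convergence in Theorem
\ref{main} is uniform on $[0,\infty[$.
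\end{theorem}

Theorem \ref{main2} below is more precise. It describes the tails, and
it shows that the cores have a universal profile, which is a solution
of $g''=g\,|\D_y|(g^2)$.

\begin{remark}
The system \eqref{ODE} is $\dot a=-\nabla W(a)$, where
\begin{equation}\label{W}
\begin{aligned}
W(a)&:=-\frac12\sum_n\log(1-a_n^2)-\sum_{k<n}d_kd_n\,G(a_k,a_n),\\
G(x,b)&:=\log\frac{1-xb+\sqrt{(1-x^2)(1-b^2)}}{|x-b|}.
\end{aligned}
\end{equation}
Up to normalization, $W$ is the renormalized energy of \cite{IM} for
$180^\circ$ walls. The scale $\delta$, the lower bound by duality and
the use of a Pohozaev identity also come from the static theory
\cite{DKMO,IM}. The plan of combining a sharp lower bound with the
stress tensor is the one used for Ginzburg--Landau vortices
\cite{Li,JS,KMMS}. The main difference is the friction. It is located
in the cores, which carry a vanishing fraction of the energy, and it
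depends on their inner structure. We obtain it from a rigidity result
for the cores, Proposition \ref{core}.
\end{remark}

\begin{remark}
The theorems have two limitations. We do not follow the solution
through a collision, and collisions do occur, for instance when $N=2$,
$d_1=d_2$ and $a_1^0=-a_2^0$. We also do not allow perturbations
depending on $x_2$, which could produce cross-tie patterns.
\end{remark}

\section{Asymptotic description}

We first rescale the problem. Set $\eta:=h/\eps$, so that
\begin{equation}\label{scales}
\eta\to0,\qquad L\to\infty,\qquad
\frac h\delta=\frac{\eta^2}{2L}\to0 .
\end{equation}
The symbol $\|\cdot\|$ denotes the $L^2$ norm, on $\omega$ for
magnetizations and on $\R^2$ for fields. We also use the scalar
product
$$
(v,w)_*:=\delta L\int_I\av{v\cdot w}\,dx
=\frac{2L^2}{\eta^2}\int_\omega v\cdot w
$$
and its norm $\|\cdot\|_*$. Let
$\bM:=\frac{2L}{h}\overline u$ and $\bH:=\frac{2L}{h}H$, so that
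$\div(\bH+\bM)=0$. The equation and the normalized energy are
\begin{gather}
\D_su-\alpha^{-1}u\wedge\D_su=\cT(u)
:=\Delta u+|\nabla u|^2u+\delta^{-1}\big(\bH-(u\cdot\bH)u\big),
\label{slow}\\
\cE(u):=\frac{2L^2}{h^2}E(u)
=\frac12\|\nabla u\|_*^2+\frac14\|\bH\|^2 .\nonumber
\end{gather}
By \eqref{data}, our solutions satisfy
\begin{equation}\label{diss}
\cE(u(s))+\int_0^s\|\D_su\|_*^2\le\frac{\pi N}2L+C_0 .
\end{equation}
This inequality remains true if the origin of time is moved forward,
and it is the only form of the energy inequality that we shall use.

Let $\cA(b)$ be the set of $u\in H^1(\omega;S^2)$ which have walls at
$b$ and satisfy $\cE(u)\le\frac{\pi N}2L+C_0$. The point $b$ always
stays in a compact subset of $\cD$. Constants may depend on this
subset and on $N,\alpha,C_0$, and $\eps$ is taken small enough
accordingly. We write $\cL:=\R\times\,]-h/2,h/2[$ and
$\sigma_n:=(-1)^{N-n}$, and we identify $(x,z)$ with $\zeta=x+iz$.

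The tails are described by the function
$$
\Phi_b(\zeta):=-\sum_n
\frac{d_n\sqrt{1-b_n^2}}{(\zeta-b_n)\sqrt{1-\zeta^2}},
$$
which is meromorphic outside $\R\setminus I$. Near $b_n$,
\begin{equation}\label{pole}
\Phi_b(\zeta)=-d_n\Big(\frac1{\zeta-b_n}+\D_nW(b)\Big)+O(|\zeta-b_n|).
\end{equation}
Let $V_b+iU_b$ be the primitive of $\Phi_b$ in the upper half-plane
$\R^2_+$ which vanishes at infinity. On $\R\setminus I$ we have
$V_b=0$. On $I$ we have $V_b=\sum_nd_nG(\cdot,b_n)$, and $U_b$ is a
step function with jump $\pi d_n$ at $b_n$. We set
$\bH_b:=-\nabla[U_b(x,|z|)]$. Its components satisfy
$(\bH_{b,1}-i\bH_{b,3})^2=-\Phi_b^2$.

For the cores, let $\ell(y):=\log(2+|y|)$. A \emph{core profile} is a
function $g\in H^1_{loc}(\R)$ with the following properties.
\begin{itemize}
\item[(a)] $g(0)=0$, $g'\in L^2(\R)$, and
$g(y)-\sgn(y)\sqrt{\ell(y)}$ is bounded.
\item[(b)] $g^2$ is the trace of a harmonic function $\Psi$ on
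$\R^2_+$ such that $\nabla(\Psi-\log|\zeta+i|)\in L^2(\R^2_+)$.
\item[(c)] $g''+wg=0$, where $w:=\D_z\Psi|_{z=0}\in H^{-1/2}_{loc}(\R)$.
\end{itemize}

\begin{theorem}\label{main2}
There is exactly one core profile $g_*$. Under the assumptions of
Theorem \ref{main}, let $S<S^*$. For $\eps$ small enough and all
$s\in[0,S]$ we have $u^\eps(s)\in\cA(b^\eps(s))$, where $b^\eps\to a$
uniformly on $[0,S]$. Moreover, uniformly for $s$ outside a subset of
$[0,S]$ whose measure tends to zero,
\begin{gather*}
L\,m_1^\eps(s)-V_{a(s)}\to0\quad\text{in }L^2(I),\\
\sigma_n\sqrt{L/2}\;m_2^\eps\big(s,b_n^\eps(s)+\delta y\big)\to g_*(y)
\quad\text{locally uniformly in }y .
\end{gather*}
\end{theorem}

The proof has four parts. Subsection \ref{s1} treats the core
profile. Subsection \ref{s2} gives estimates in $\cA(b)$, which will
hold at all times. Subsection \ref{s3} computes the force on a wall at
the times when the dissipation is bounded. Subsection \ref{s4} balances
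this force with the friction, and deduces Theorems \ref{main} and
\ref{global}.

\subsection{The profile of the cores}\label{s1}

\begin{proposition}\label{core}
There is at most one core profile. It is smooth and satisfies
$$
g'>0,\qquad \int_\R g'^2=\frac\pi2 .
$$
\end{proposition}

Existence will be a by-product of Subsections \ref{s3} and \ref{s4}.

\begin{proof}
\emph{Step 1. Regularity.} On a half-disc of radius one centered at
$y_0\in\R$, the $H^1$ norms of $\Psi$ and of its trace $g^2$ are
$O(\ell(y_0))$. Local regularity for the Dirichlet problem shows that
$g^2\in H^k_{loc}$ implies $w\in H^{k-1}_{loc}$, and then (c) gives
$g\in H^{k+1}_{loc}$. Hence $g$ and $\Psi$ are smooth up to the
boundary, and $|\nabla\Psi|\le C\ell(y)^C$. Interior estimates and (b)
also give
\begin{equation}\label{infty}
z\,\nabla\Psi(0,z)\to(0,1)\qquad\text{as }z\to\infty .
\end{equation}

\emph{Step 2. We show that $w>0$.} The harmonic function
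$\tilde w:=\D_z\Psi$ has trace $w$, and on the boundary
\begin{equation}\label{robin}
-\D_z\tilde w=(g^2)''=2g'^2-2g^2w .
\end{equation}
Suppose that $\tilde w$ takes a value $-2c<0$. The harmonic function
$B:=\operatorname{Re}(1-i\zeta)^{1/2}$ grows like $|\zeta|^{1/2}$ and
satisfies $B>0$, $|\nabla B|\le1/2$. For small $\gamma>0$ the function
$\tilde w+\gamma B$ therefore has a minimum, less than $-c$, at a
boundary point $y_\gamma$. At this point \eqref{robin} gives
$$
2g'^2+2cg^2\le\gamma/2 .
$$
Since $|g|\to\infty$ at infinity, $y_\gamma$ stays bounded as
$\gamma\to0$. We obtain a point where $g=g'=0$, so that $g\equiv0$ by
(c). This is absurd, and thus $\tilde w\ge0$. At a zero of $w$, Hopf's
lemma would give $\D_z\tilde w>0$, against \eqref{robin}.

\emph{Step 3. A first integral.} A nonnegative harmonic function is
the sum of a multiple of $z$ and of the Poisson integral of its trace.
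With \eqref{infty} this yields $\int w=\pi$ and
$$
\D_y\Psi-i\D_z\Psi=\frac1\pi\int\frac{w(t)}{\zeta-t}\,dt,\qquad
(g^2)'(y)=\frac1\pi\,{\rm p.v.}\!\int\frac{w(t)}{y-t}\,dt .
$$
By (c) we have $(g'^2)'=-w\,(g^2)'$. So, for $\theta\in C_c^\infty(\R)$,
$$
\int\theta'g'^2
=\frac1{2\pi}\iint\frac{\theta(y)-\theta(t)}{y-t}\,w(y)w(t)\,dy\,dt
=\int\theta'k,
$$
where
$$
k(r):=\frac1\pi\iint_{t<r<y}\frac{w(y)w(t)}{y-t}\,dy\,dt,\qquad
\int k=\frac1{2\pi}\Big(\int w\Big)^2=\frac\pi2 .
$$
Both $g'^2$ and $k$ are integrable, hence they are equal. As $k$ is
locally bounded away from zero, $g'$ does not vanish, and $g'>0$ by
(a). It follows from (c) that $g'$ is monotone on each half-line.
Therefore $g'\to0$ at infinity and $\int w|g|=2g'(0)<\infty$.

\emph{Step 4. Uniqueness.} We use the convexity with respect to $g^2$,
in the manner of \cite{BO}; for N\'eel walls see also \cite{CM}. Let
$g_1,g_2$ be two profiles and $D:=g_2^2-g_1^2$. By (a) we have
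$|D|\le C(1+|g_j|)$ for $j=1,2$, so $(w_1-w_2)D$ is integrable.
Green's formula gives
\begin{equation}\label{green}
\int_{\R^2_+}|\nabla(\Psi_2-\Psi_1)|^2=\int_\R(w_1-w_2)D .
\end{equation}
To justify it, test the Laplace equation with a bounded truncation of
$\Psi_2-\Psi_1$ times a logarithmic cut-off, then remove the cut-off
and the truncation in this order.

The quotient $q:=g_2/g_1$ is smooth and positive. The Wronskian
$j:=g_1g_2'-g_2g_1'=g_1^2q'$ satisfies $j'=(w_1-w_2)g_1g_2$, whence
$(w_1-w_2)D=j'(q-q^{-1})$. For large $|y|$ we have
$|j(q-q^{-1})|\le C(g_1'+g_2')$, which tends to zero. Integrating by
parts, we find that the right side of \eqref{green} equals
$-\int g_1^2q'^2(1+q^{-2})\le0$. Thus $D$ is constant, and $D(0)=0$.
\end{proof}

\subsection{Magnetizations of low energy}\label{s2}

The first lemma does not require any information on the walls.

\begin{lemma}\label{flat}
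If $\cE(u)\le CL$, then uniformly on $I$
$$
m_3^2\le1-m_1^2-m_2^2=o(1/L).
$$
\end{lemma}

\begin{proof}
The assumption gives $\|\nabla u\|\le C\eta/\sqrt L$ and
$\|H\|\le Ch/\sqrt L$. Let $J\subset I$ be an interval of length $h$
and $Q:=J\times\,]-h/2,h/2[$. Choose
$\phi\in C_c^\infty(J\times\,]0,h[)$ with $\int\phi(x,h/2)\,dx=h$ and
$\|\nabla\phi\|\le C$. Then $\int_Q\nabla\phi=he_3$, while
$\int_Qu\cdot\nabla\phi=-\int H\cdot\nabla\phi$. With Poincar\'e's
inequality on $Q$ we get
$$
\|u_3\|_{L^2(Q)}\le C\|H\|_{L^2(J\times\R)}+Ch\|\nabla u\|_{L^2(Q)} .
$$
Summing over a cover by such squares, we see that
$v:=u-(m_1,m_2,0)$ satisfies $\|v\|\le Ch/\sqrt L$. Since
$\|\D_xv\|\le\|\D_xu\|$,
$$
1-m_1^2-m_2^2=\av{|v|^2}
\le h^{-1}\big(\|v\|^2+2\|v\|\,\|\D_xv\|\big)\le C(h+\eta)/L .
\qedhere
$$
\end{proof}

Next we regularize $U_b$. Let $p$ be one of the points
$b_1,\dots,b_N,\pm1$, and let $c_p$ be the mean of the two one-sided
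limits of $U_b(\cdot,0)$ at $p$. In the half-disc $|\zeta-p|<\delta$
we replace $U_b$ by $c_p+\delta^{-1}|\zeta-p|(U_b-c_p)$. We evaluate
the resulting function at $(x,(|z|-h/2)_+)$, which defines a function
$\tilde U$ on $\R^2$, and we set $\tilde\bH:=-\nabla\tilde U$.

In $\cL$ the function $\tilde U$ does not depend on $z$. In $\omega$,
\begin{equation}\label{Utilde}
\D_x\tilde U=\frac{\pi}{2\delta}\sum_nd_n\one_{\{|x-b_n|<\delta\}} .
\end{equation}
The gradient is $O(1/\delta)$ in the half-discs, and $|\Phi_b|^2$ is
$O(|\zeta\mp1|^{-1})$ near $\pm1$ and $O(|\zeta|^{-4})$ at infinity.
Together with \eqref{pole} this gives
\begin{equation}\label{Htilde}
\|\tilde\bH\|^2_{L^2(\cL)}\le Ch/\delta,\qquad
\|\tilde\bH\|^2=2\pi NL+O(1).
\end{equation}

\begin{lemma}\label{lower}
For $u\in\cA(b)$ we have $\cE(u)\ge\frac{\pi N}2L-C$ and
\begin{equation}\label{bounds}
\|\nabla u\|_*+\|\bH-\tilde\bH\|+\|\bH\|_{L^2(\cL)}\le C .
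\end{equation}
\end{lemma}

\begin{proof}
Set
$$
f_n:=L(1-d_nm_1)=\tfrac L2\av{|u-d_ne_1|^2}.
$$
Lemma \ref{flat} gives $f_n(b_n)=o(1)$. The second expression of $f_n$
shows that, for $x<x'$,
\begin{equation}\label{holder}
\Big|\sqrt{f_n(x')}-\sqrt{f_n(x)}\Big|
\le\sqrt{\frac{x'-x}{2\delta}}\;\|\one_{[x,x']}\D_xu\|_* .
\end{equation}
Let $\bar f_n$ be the mean of $f_n$ on $[b_n-\delta,b_n+\delta]$.
Using \eqref{holder} on each half of this interval, and
$(A+B)^2\le\frac{11}{10}A^2+11B^2$, we obtain
\begin{equation}\label{fbar}
\sum_n\bar f_n\le\frac{11}{80}\|\D_xu\|_*^2+o(1).
\end{equation}
On the other hand, by $\div(\bH+\bM)=0$ and \eqref{Utilde},
$$
\int\bH\cdot\tilde\bH=\int\bM\cdot\nabla\tilde U
=2\pi NL-2\pi\sum_n\bar f_n .
$$
Expanding the square and using \eqref{Htilde}, we find
$$
\frac14\|\bH\|^2=\frac{\pi N}2L+\frac14\|\bH-\tilde\bH\|^2
-\pi\sum_n\bar f_n+O(1).
$$
Since $11\pi/80<9/20$, it follows that
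$$
\cE(u)\ge\frac{\pi N}2L+\frac14\|\bH-\tilde\bH\|^2
+\frac1{20}\|\nabla u\|_*^2-C .
$$
This and \eqref{Htilde} prove the lemma.
\end{proof}

To get pointwise information we introduce a stream function. Write
$(\bH_1+\bM_1,\bH_3+\bM_3)=(\D_z\psi,-\D_x\psi)$ and set, for $z>0$,
\begin{equation}\label{V}
V(x,z):=\tfrac12\big(\psi(x,z+h/2)-\psi(x,-z-h/2)\big).
\end{equation}
This function is harmonic in $\R^2_+$. Its trace is
$$
V(x,0)=L\,\overline{m}_1(x)+r(x),\qquad
r:=\frac12\int_{-h/2}^{h/2}\bH_1\,dz,
$$
where $\overline m_1$ is extended by zero. The gradient of $V$ is a
linear expression in $\bH$, and the same expression in $\tilde\bH$
equals $\nabla V_b$ outside the half-discs. Moreover
$\Phi_b(\cdot+i\delta)-\Phi_b$ is bounded in $L^2$ outside the
half-discs, and $\Phi_b(\cdot+i\delta)$ is bounded in $L^2$ inside
them. Hence \eqref{bounds} gives
\begin{equation}\label{R}
\|r\|^2_{L^2(\R)}\le Ch=o(\delta),\qquad
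\|\nabla R\|_{L^2(\R^2_+)}\le C,\qquad R:=V-V_b(\cdot+i\delta).
\end{equation}
The mean of $R(\cdot,0)$ on $[2,3]$ tends to zero. So, by the trace
theorem, $R(\cdot,0)$ and $Lm_1$ are bounded in $L^2(I)$.

\begin{lemma}\label{point}
Let $u\in\cA(b)$, and let $4\rho$ be the least distance between the
points $-1,b_1,\dots,b_N,1$. If $x=b_n+\delta y$ and
$|x-b_n|\le\rho$, then
\begin{equation}\label{pt}
\Big|\sqrt{f_n(x)}-\sqrt{\ell(y)}\Big|\le C,\qquad
\sqrt{L/2}\;\chi_b(x)m_2(x)\ge\tfrac12\sqrt{\ell(y)}-C .
\end{equation}
Moreover $\chi_bm_2\to1$ uniformly at any fixed positive distance from
the points $b_n$.
\end{lemma}

\begin{proof}
Consider two intervals of length $\delta$ contained in an interval of
length $\lambda\delta$, with $\lambda\ge2$. The means of $R(\cdot,0)$
on these two intervals differ by at most $C\sqrt{\log\lambda}$. This
follows from \eqref{R} by applying Poincar\'e's inequality on dyadic
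half-annuli and then the Cauchy--Schwarz inequality. The means of $r$
on such intervals are $o(1)$.

For $|x-b_n|\le2\rho$ we have $d_nV_b(x+i\delta)=L-\ell(y)+O(1)$, and so
$$
f_n=\ell(y)-d_nR+d_nr+O(1).
$$
By \eqref{fbar} and \eqref{bounds}, the mean of $R$ on
$[b_n,b_n+\delta]$ is bounded. The mean of $f_n$ on $[x,x+\delta]$ is
therefore $\ell(y)+O(\sqrt{\ell(y)})$. With \eqref{holder} this gives
the first estimate of \eqref{pt}.

At a fixed distance from the walls $V_b(x+i\delta)$ is bounded, and
the same argument shows that the means of $m_1$ on intervals of length
$\delta$ are $O(L^{-1/2})$. The oscillation of $m_1$ on such an
interval is also $O(L^{-1/2})$, by \eqref{bounds}. Thus $m_1\to0$
there, and $|m_2|\to1$ by Lemma \ref{flat}. That lemma also gives
\begin{equation}\label{gf}
\frac L2m_2^2=f_n\Big(1-\frac{f_n}{2L}\Big)+o(1),
\end{equation}
and $f_n\le L+C\sqrt L$ for $|x-b_n|\le\rho$. Hence $m_2$ can vanish
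only within $C\delta$ of the points $b_n$. Elsewhere its sign is that
of $\chi_b$, by the condition at the midpoints. The remaining claims
follow.
\end{proof}

\begin{lemma}\label{exist}
For every $b\in\cD$, if $C_0$ is large enough, then $\cA(b)$ is
nonempty for all small $\eps$.
\end{lemma}

\begin{proof}
Let $\theta$ be a cut-off with values in $[0,1]$, equal to $1$ near
$0$ and supported in $[0,\rho]$. Put
$$
v(\zeta):=-\frac12\sum_nd_n\,\theta(|\zeta-b_n|)
\log(\delta^2+|\zeta-b_n|^2),
$$
$$
m_1:=v(\cdot,0)/L,\qquad
u:=\Big(m_1,\ \chi_b\sqrt{1-m_1^2},\ 0\Big).
$$
This map has walls at $b$. Near $b_n$ we have $f_n=f(y)$, where
$f(y):=\frac12\log(1+y^2)$, and $1-m_1^2\ge f/L$. Therefore
$\|\nabla u\|_*^2\le N\int f'^2/f+o(1)\le C$.

Let $\psi$ be odd in $z$, equal to $v(x,z-h/2)$ for $z>h/2$ and to
$2zv(x,0)/h$ in $\cL$. The field $\bH$ is the orthogonal projection on
gradients of $(\D_z\psi,-\D_x\psi)-(\bM_1,\bM_3)$. Hence
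$$
\|\bH\|^2\le2\int_{\R^2_+}|\nabla v|^2+h\int_\R|\D_xv(x,0)|^2
=2\pi NL+O(1).\qedhere
$$
\end{proof}

\subsection{The force on a wall}\label{s3}

\begin{proposition}\label{force}
Let $u=u^\eps\in\cA(b^\eps)\cap H^2(\omega)$ be a sequence such that
$\D_{\bf n}u=0$, $b^\eps\to a\in\cD$, and $\|\cT(u)\|_*$ is bounded.
Let $J\subset I$ be a compact interval which contains $a_n$ in its
interior and no other $a_k$. Then there is a core profile $g_*$ and,
with $y=(x-b_n^\eps)/\delta$,
\begin{align}
&Lm_1\to V_a\quad\text{in }L^2(I),\label{c1}\\
&(\cT(u),\one_J\D_xu)_*\to\pi\,\D_nW(a),\label{c2}\\
&\sigma_n\sqrt{L/2}\;m_2(b_n^\eps+\delta y)\to g_*(y)
\quad\text{locally uniformly},\label{c3}\\
&\Big\|\one_J\Big(\D_xu-\frac{\sigma_n}{\delta}\sqrt{2/L}\;
g_*'(y)\,e_2\Big)\Big\|_*\to0 .\label{c4}
\end{align}
\end{proposition}

\begin{proof}
All the limits are unique, so we may extract subsequences freely. We
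write $\cT$ for $\cT(u)$ and $b$ for $b^\eps$. We shall often use the
identity
\begin{equation}\label{weak}
(\cT,v)_*=-(\nabla u,\nabla v)_*+L\int_I\av{\bH\cdot v}\,dx,
\qquad v\in H^1(\omega),\quad v\cdot u=0 .
\end{equation}

\medskip
\emph{Step 1. There is no structure across the thickness.} We show
that
\begin{equation}\label{thin}
\|\D_zu\|_*\to0,\qquad L\|u-m\|_\infty\to0,\qquad\|u_3\|_\infty\to0,
\end{equation}
and that, for every compact interval $I'\subset I$,
\begin{equation}\label{film}
\|\bH\|_{L^2(\omega')}+\|\bM_3\|_{L^2(\omega')}\to0,\qquad
\omega':=I'\times\,]-h/2,h/2[ .
\end{equation}

By \eqref{bounds} and the assumption,
$\|\nabla u\|+\|\cT\|\le C\eta/L$. On a rectangle the Neumann
condition gives $\|\nabla^2u\|=\|\Delta u\|$. Ladyzhenskaya's
inequality, applied on squares of side $h$, gives
$\|\nabla u\|_{L^4}^2\le
C\|\nabla u\|(\|\nabla^2u\|+h^{-1}\|\nabla u\|)$. We insert this in
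the definition of $\cT$ and absorb the term containing
$\|\nabla^2u\|$. In view of \eqref{scales} and $h\le\eta$,
$$
h\|\nabla^2u\|\le C\Big(\frac{h\eta}L+\frac h\delta
+\frac{\eta^2}{L^2}\Big)\le\frac{C\eta^2}L .
$$
Since $\D_zu$ vanishes for $z=\pm h/2$, we have
$\|\D_zu\|\le h\|\nabla^2u\|$, so that $\|\D_zu\|_*\le C\eta$. The
oscillation of $u$ on a square of side $h$ is at most
$C(\|\nabla u\|+h\|\nabla^2u\|)\le C\eta/L$. With Lemma \ref{flat}
this proves \eqref{thin}.

Next, for any $v\in H^1(\cL)$ extended by zero,
\begin{equation}\label{local}
\|H(v)+v_3e_3\|_{L^2(\cL)}\le Ch\|\nabla v\|_{L^2(\cL)} .
\end{equation}
Indeed $v\mapsto H(v)$ is a contraction in $L^2$ and
$\|v-\av v\|\le h\|\D_zv\|$, so we may assume that $v$ is independent
of $z$. Then, after a Fourier transform in $x$, the map
$v\mapsto H(v)+v_3e_3$ is given in $\cL$ by a matrix whose nonzero
entries have moduli $\frac12(2-p_+-p_-)$ and $\frac12|p_+-p_-|$, where
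$p_\pm=e^{-|\xi|(h/2\mp z)}$. These entries are $O(h|\xi|)$.

We apply \eqref{local} to $\theta u$, where $\theta\in C_c^\infty(I)$
equals $1$ near $I'$. The field of $(1-\theta)u$ is $O(h)$ on
$\omega'$, because its sources have total size $O(h)$ and lie at a
fixed distance. Therefore
\begin{equation}\label{HM}
\|\bH+\bM_3e_3\|_{L^2(\omega')}\le C(\eta+L\sqrt h)\to0 .
\end{equation}
In particular $\bM_3$ is bounded in $L^2(\omega')$, for any $I'$. Now
multiply the third component of the definition of $\cT$ by
$\delta\theta^2\bM_3$ and integrate. Using \eqref{HM},
$\|u_3\|_\infty\to0$ and
$\int\theta^2u_3\Delta u_3\le\int\theta'^2u_3^2$, we obtain
$$
\int\theta^2\bM_3^2\le C\delta\|\cT\|
+2\|u_3\|_\infty^2\big(\|\nabla u\|_*^2+\|\theta'\|_*^2\big)+o(1)\to0 .
$$
This proves \eqref{film}.

\medskip
\emph{Step 2. The outer field.} Write $\bH=-\nabla U$. By
\eqref{bounds}, and with a suitable additive constant,
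$\phi:=U-\tilde U$ converges weakly in $H^1_{loc}(\R^2)$ to a function
$\phi_*$ with $\nabla\phi_*\in L^2$. This function is harmonic outside
the segment $\overline I\times\{0\}$. Traces converge strongly in
$L^2(I)$, and
$\int_I\av{|\phi-\phi(\cdot,0)|^2}\le h\|\nabla\phi\|^2$. Hence
\begin{equation}\label{trace}
\int_I\av{|\phi-\phi_*(\cdot,0)|^2}\,dx\to0 .
\end{equation}

Let $\theta\in C_c^\infty(I\setminus\{a_1,\dots,a_N\})$. Above its
support we have $|u_2|\ge1/2$, by Lemma \ref{point} and \eqref{thin},
and $\D_x\tilde U=0$. Taking $v=\theta\,(e_1-u_1u_2^{-1}e_2)$ in
\eqref{weak}, and noting that $\|1\|_*\to0$, we find
$$
\int_I\theta'\av\phi\,dx=\int_I\theta\av{\bH_1}\,dx=O(1/L).
$$
So the trace of $\phi_*$ is constant between consecutive walls. A
function of class $H^{1/2}$ cannot jump, so the trace is constant on
$I$. Being harmonic outside the segment, with finite Dirichlet
integral, $\phi_*$ is constant. We have proved that
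$\bH-\tilde\bH\rightharpoonup0$ in $L^2(\R^2)$. Consequently
$\nabla R\rightharpoonup0$, and $R(\cdot,0)\to0$ in $L^2(I)$. This
gives \eqref{c1}.

We now claim that, for $\theta\ge0$ smooth and compactly supported in
$(I\times\R)\setminus\{a_1,\dots,a_N\}$,
\begin{equation}\label{strong}
\int\theta\,|\bH-\bH_a|^2+\|\sqrt\theta\,\nabla u\|_*^2\to0 .
\end{equation}
Away from the axis $z=0$ this holds because $U$ is harmonic. So we may
assume that $\theta$ is supported in a small disc centered on the
axis, and is independent of $z$ near the axis. We normalize $U$ so
that its limit $U_*$ vanishes on the diameter of the disc.

Take $v=\theta\,(u-u_2^{-1}e_2)$ in \eqref{weak}. Since
$$
\nabla u\cdot\nabla v=\theta|\nabla u|^2+\theta u_2^{-2}|\nabla u_2|^2
-u_2^{-1}\,\D_x\theta\,\D_xu_2,
$$
we get $\int\theta\,\bM\cdot\bH\ge2\|\sqrt\theta\,\nabla u\|_*^2-o(1)$.
Testing $\div(\bH+\bM)=0$ with $\theta U$ gives
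$$
\int\theta|\bH|^2+\int\theta\,\bM\cdot\bH
=\int U\,\bH\cdot\nabla\theta+2\int_I\D_x\theta\,\av{Lu_1\,U}\,dx .
$$
The last term tends to zero. Indeed $\int_I\av{|Lu_1|^2}$ is bounded,
by \eqref{c1} and \eqref{thin}, while $\av{U^2}\to0$ in $L^1$ on the
diameter, by \eqref{trace}. The preceding term tends to
$\int U_*\bH_a\cdot\nabla\theta=\int\theta|\bH_a|^2$. Thus
$$
\limsup\Big(\int\theta|\bH|^2+2\|\sqrt\theta\,\nabla u\|_*^2\Big)
\le\int\theta|\bH_a|^2,
$$
and \eqref{strong} follows from the weak convergence of $\bH$.

\medskip
\emph{Step 3. The stress identity.} Let $X\in C_c^\infty(I)$. Let
$\bX$ be a compactly supported Lipschitz vector field on $\R^2$, equal
to $(X(x),0)$ in $\cL$. We view $\bX$ as a complex function. Then
\begin{equation}\label{stress}
\begin{aligned}
2(\cT,X\D_xu)_*={}&-(X'\D_xu,\D_xu)_*+(X'\D_zu,\D_zu)_*
-\int X'\bM_3\bH_3\\
&+\operatorname{Re}\int_{\R^2}\D_{\bar\zeta}\bX\;(\bH_1-i\bH_3)^2 .
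\end{aligned}
\end{equation}
The first two terms come from $\Delta u$, by integration by parts. The
last integral is $\int\nabla\bX:(\bH\otimes\bH-\frac12|\bH|^2{\rm Id})$.
If $\bM$ is smooth and compactly supported in $\omega$, this equals
$$
\int X\bH_1\div\bM=\int X\,\bH\cdot\D_x\bM+\int X'\bM_3\bH_3,
$$
because $\D_z\bH_1=\D_x\bH_3$. The general case follows by
approximating $\bM$ and $X\D_x\bM$ in $L^2$. This proves
\eqref{stress}.

Let $\theta$ be a radial cut-off, supported in a small disc centered
at $a_n$ and equal to $1$ near $a_n$. Let $p(\zeta)$ be either $1$ or
$\zeta-a_n$. We take $X:=(\theta p)(x,0)$ and
$$
\bX(x,z):=(\theta p)\big(x,\ \sgn(z)(|z|-h/2)_+\big).
$$
By \eqref{thin} and \eqref{film}, the second and third terms of
\eqref{stress} tend to zero, and so does the part of the last integral
over $\cL$. Outside $\cL$, the function $\D_{\bar\zeta}\bX$ vanishes
near $a_n$. By \eqref{strong} the last term therefore tends to
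$$
-\operatorname{Re}\int_{\R^2}\D_{\bar\zeta}\theta\;p\,\Phi_a^2
=\pi\operatorname{Res}_{a_n}(p\,\Phi_a^2).
$$
By \eqref{pole} the residue is $2\D_nW(a)$ if $p=1$, and it is $1$ if
$p=\zeta-a_n$.

Recall from \eqref{strong} that, in $J$, the norm $\|\D_xu\|_*$
concentrates at $a_n$. The choice $p=1$ thus gives \eqref{c2}. For
$p=\zeta-a_n$ we have $\|X\D_xu\|_*\to0$, so the left side of
\eqref{stress} tends to zero. We obtain the Pohozaev relation
\begin{equation}\label{poho}
\|\one_J\D_xu\|_*^2\to\pi .
\end{equation}

\medskip
\emph{Step 4. The core.} Let $g^\eps(y)$ be the left side of
\eqref{c3}. We have $g^\eps(0)=0$ and
$\int|\D_yg^\eps|^2dy\le\frac12\|\D_xu\|_*^2$. So $g^\eps$ converges
locally uniformly, and weakly in $H^1_{loc}$, to a function $g$. By
\eqref{gf}, $f_n(b_n+\delta y)\to g^2(y)$. Then \eqref{pt} shows that
$g$ satisfies (a).

By \eqref{R}, the harmonic functions $L-d_nV(b_n+\delta\zeta)$
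converge weakly in $H^1_{loc}$ to a function $\Psi$ which satisfies
(b). By \eqref{bounds}, for suitable constants $c^\eps$, the functions
$U(b_n+\delta\zeta)-c^\eps$ converge weakly in $H^1_{loc}(\R^2)$ to a
function $U_\infty$. Formula \eqref{V} gives, for $z>0$,
$$
\D_z\Psi(y,z)=\frac{d_n}2\,\D_y\big(U_\infty(y,z)+U_\infty(y,-z)\big),
$$
so that $w=d_n\D_yU_\infty(\cdot,0)$.

Let $\theta\in C_c^\infty(\R)$ and take $v=\theta(y)\,e_3\wedge u$ in
\eqref{weak}. We integrate the field term by parts and multiply by
$\sigma_nd_n/\sqrt{2L}$. With $\gamma:=\sigma_n\sqrt{L/2}\,u_2$ the
result is
$$
d_n\int\theta'\av{u_1\D_y\gamma-\gamma\,\D_yu_1}\,dy
+d_n\int\av{(U-c^\eps)\,\D_y(\theta\gamma)}\,dy=O(\delta).
$$
On the support of $\theta$, the map $u$ tends uniformly to $d_ne_1$.
There $\gamma$ and $\D_y\gamma$ are bounded in $L^2(dy\,dz/h)$, and
$\D_yu_1$ is $O(L^{-1/2})$ in this space. Also
$\av\gamma=g^\eps$. Finally $U-c^\eps\to U_\infty(\cdot,0)$ in the
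same space, as in \eqref{trace}, because $h/\delta\to0$. In the limit,
$$
\int\theta'g'+d_n\int U_\infty(y,0)\,(\theta g)'\,dy=0 .
$$
This is (c). So $g$ is a core profile, and it is unique by Proposition
\ref{core}. This proves \eqref{c3}.

Let $Y:=\sigma_n\delta^{-1}\sqrt{2/L}\,g_*'(y)e_2$. Both
$\|\one_JY\|_*^2$ and $(\one_J\D_xu,Y)_*$ tend to $2\int g_*'^2$,
which equals $\pi$ by Proposition \ref{core}. Together with
\eqref{poho}, this gives \eqref{c4}.
\end{proof}

\subsection{The law of motion}\label{s4}

\begin{proof}[Proof of Theorems \ref{main2} and \ref{main}]
Let $u=u^\eps$. We first check that Proposition \ref{force} can be
applied to $u(s)$. For almost every $s$, \eqref{slow} shows that
$\Delta u+|\nabla u|^2u\in L^2(\omega)$, with the Neumann condition in
the weak sense. After even reflections across the sides of $\omega$,
we have a weak solution of $-\Delta u=A\cdot\nabla u+f$. Here
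$A_{ij}=u_i\nabla u_j-u_j\nabla u_i$ is antisymmetric and locally
square integrable, and $f\in L^2_{loc}$. In two dimensions, $H^1$
solutions of such a system belong to $W^{2,p}_{loc}$ for all $p<2$
\cite{ST}. Hence $\nabla u\in L^4$, and then $u(s)\in H^2(\omega)$ and
$\D_{\bf n}u(s)=0$. We also note that
$\|\cT(u)\|_*=\sqrt{1+\alpha^{-2}}\,\|\D_su\|_*$, and that $m$ is
continuous on $\R_+\times\overline I$.

Choose $\rho>0$ such that the points $-1,a_1^0,\dots,a_N^0,1$ are at
mutual distance at least $8\rho$, and let
$J_n:=[a_n^0-2\rho,a_n^0+2\rho]$. We prove the result on an interval
$[0,s_0]$, where $s_0>0$ depends only on $N$, $\alpha$, $C_0$ and
$\rho$. Finitely many repetitions then cover $[0,S]$, since
$a([0,S])$ is compact in $\cD$.

\medskip
\emph{Step 1. The walls persist.} Let $s_\eps\le s_0$ be the supremum
of the times up to which $u(s)\in\cA(b(s))$ for some $b(s)$ with
$|b_n(s)-a_n^0|\le\rho$ for all $n$. By \eqref{diss} and Lemma
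\ref{lower},
\begin{equation}\label{D}
\int_0^{s_\eps}\|\D_su\|_*^2\,ds\le C .
\end{equation}

We locate the walls by a functional of Modica--Mortola type, as in
\cite{BK}. Let $P\in C_c^1(\R)$ and let $\Pi$ be a primitive of $P$.
Set $\gamma_n:=\sigma_n\sqrt{L/2}\,m_2$ and
$$
Q_n(s):=\int_{J_n}\Pi(\gamma_n)\,dx,\qquad
Z_n:=\frac{\sigma_n}\delta\sqrt{2/L}\;P(\gamma_n)\one_{J_n}e_2 .
$$
Lemma \ref{point} shows that, for $x\in J_n$ with
$|x-b_n|\ge C_P\delta$, the number $\gamma_n$ has the sign of $x-b_n$
and $|\gamma_n|$ exceeds the bound of the support of $P$. So $Z_n$ is
supported in $|x-b_n|\le C_P\delta$, and
\begin{equation}\label{Q}
\begin{gathered}
\|Z_n\|_*\le C_P,\qquad 2\,Q_n'(s)=(\D_su,Z_n)_*,\\
Q_n(s)-Q_n(s')=-\big(b_n(s)-b_n(s')\big)\int P+O(\delta).
\end{gathered}
\end{equation}
Take first a fixed $P$ with $\int P=1$. Then \eqref{D} and \eqref{Q}
give
\begin{equation}\label{equi}
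|b(s)-b(s')|\le C\big(|s-s'|^{1/2}+\delta\big).
\end{equation}
We choose $s_0$ so small that this implies $|b_n(s)-a_n^0|\le\rho/2$.

The property $u(s)\in\cA(b(s))$ passes to the limit as
$s\uparrow s_\eps$. Indeed $m$ is continuous, and $d_nm_1(b_n)$ and the
values of $\chi_bm_2$ at the midpoints are close to $1$. The property
also persists for a while after any time at which it holds. Indeed, by
Lemma \ref{point}, $m_2$ has opposite signs at $b_n\pm C\delta$, with
$d_nm_1>1/2$ in between. Therefore $s_\eps=s_0$. By \eqref{equi}, a
subsequence of $b^\eps$ converges uniformly on $[0,s_0]$ to a
continuous curve $\hat a$ with $\hat a(0)=a^0$.

\medskip
\emph{Step 2. Precession does not contribute.} We claim that, for each
$P$ and each $s\le s_0$,
\begin{equation}\label{gyro}
\int_0^s(u\wedge\D_su,Z_n)_*\to0 .
\end{equation}
On the support of $Z_n$ we have $\av{|u-d_ne_1|^2}=2f_n/L\le C_P/L$.
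Since $Z_n$ is independent of $z$, replacing the first factor $u$ by
$d_ne_1$ produces an error $O(L^{-1/2}\|\D_su\|_*)$. The remaining
term is
$$
-d_n\sigma_n\sqrt{2L}\int_0^s\!\!\int_{J_n}P(\gamma_n)\,\D_sm_3 .
$$
We integrate by parts in time and use $\sqrt L\,\|m_3\|_\infty\to0$,
from Lemma \ref{flat}. The boundary terms are $o(\delta)$. For the
other term, note that
$$
\int_{J_n}|P'(\gamma_n)\,\D_s\gamma_n|\,dx
\le C_P\sqrt\delta\,\|\D_s\gamma_n\|_{L^2(I)}\le C_P\|\D_su\|_* .
$$
Now \eqref{gyro} follows from \eqref{D}.

\medskip
\emph{Step 3. Balance of force and friction.} Call a time
\emph{$M$-good} if $u(s)\in H^2(\omega)$, $\D_{\bf n}u(s)=0$ and
$\|\cT(u(s))\|_*\le M$. By \eqref{D}, the other times in $[0,s_0]$
form a set of measure at most $C/M^2$. Proposition \ref{force} applies
along any sequence of $M$-good times, after extraction. Hence its
conclusions, with $\hat a(s)$ in place of $a$, hold uniformly over the
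$M$-good times. In particular the core profile $g_*$ exists.

The function $P_*:=g_*'\circ g_*^{-1}$ is smooth and positive on $\R$,
and
$$
\int P_*=\int g_*'^2=\frac\pi2 .
$$
Let $\theta_j\in C_c^\infty(\R;[0,1])$ be equal to $1$ on $[-j,j]$,
and take $P:=\theta_jP_*$. By \eqref{c3} and \eqref{c4}, uniformly
over the $M$-good times,
$$
\|\one_{J_n}\D_xu-Z_n\|_*\to
\kappa_j:=\sqrt2\,\big\|(1-\theta_j(g_*))\,g_*'\big\|_{L^2(\R)} .
$$
So \eqref{c2} gives, at these times,
$$
\big|(\cT(u),Z_n)_*-\pi\,\D_nW(\hat a(s))\big|
\le\kappa_j\|\cT(u)\|_*+o(1).
$$
By \eqref{D} and the Cauchy--Schwarz inequality, the integral of the
left side over the other times is at most $C_P/M$. We let
$\eps\to0$ and then $M\to\infty$, and obtain
$$
\limsup_{\eps\to0}\int_0^{s_0}
\big|(\cT(u),Z_n)_*-\pi\,\D_nW(\hat a)\big|\,ds\le C\kappa_j,
$$
with $C$ independent of $j$. Now take the product of \eqref{slow} with
$Z_n$, integrate in time, and use \eqref{Q} and \eqref{gyro}. This
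yields
$$
\Big|\,2\big(\hat a_n(s)-a_n^0\big)\int\theta_jP_*
+\pi\int_0^s\D_nW(\hat a)\Big|\le C\kappa_j .
$$
As $j\to\infty$ we have $\kappa_j\to0$ and
$2\int\theta_jP_*\to\pi$. Hence $\hat a$ solves
$\dot a=-\nabla W(a)$, which is \eqref{ODE}. Thus $\hat a=a$, and the
whole family $b^\eps$ converges.

The last assertions of Theorem \ref{main2} follow from \eqref{c1} and
\eqref{c3}, by letting $M$ tend to infinity slowly as $\eps\to0$.
Theorem \ref{main} follows from Lemma \ref{point} and the identity
$\av{|u-\chi_be_2|^2}=2(1-\chi_bm_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
The function $G(a_k,\cdot)$ decreases on $]a_k,1]$ and vanishes at
$1$. Set $a_{N+1}:=1$. For alternating polarities, the sum over $n>k$
in \eqref{W} is an alternating sum of decreasing terms. Therefore
$$
W(a)\ge-\frac12\sum_n\log(1-a_n^2)
+\sum_{k<N}\big(G(a_k,a_{k+1})-G(a_k,a_{k+2})\big),
$$
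and every term on the right is nonnegative. An upper bound on $W$
keeps the $a_n$ away from $\pm1$. By downward induction on $k$, it
also bounds $a_{k+1}-a_k$ from below. So the sublevel sets of $W$ are
compact in $\cD$, and $S^*=\infty$.

By Sard's theorem there is a regular value $c>W(a^0)$ of $W$. The flow
of \eqref{ODE} at time one maps $K_0:=\{W\le c\}$ to a compact subset
of its interior. Suppose that $u^\eps(s_1)\in\cA(b)$ with $b\in K_0$.
We claim that $u^\eps$ has walls throughout $[s_1,s_1+1]$, at a
distance $o(1)$ from the trajectory issued from $b$, uniformly in
$s_1$ and $b$. Otherwise we could extract a sequence with $b$
convergent and shift the origin of time to $s_1$. As \eqref{diss} is
preserved, this would contradict Theorem \ref{main2}.

By induction, for small $\eps$, the walls lie in $K_0$ at all integer
times, and in a compact neighborhood $K$ of $K_0$ at all times. If
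$N=1$ we have $W''\ge1$, so the flow at time one contracts distances
by a factor $e^{-1}$. The errors made on successive unit intervals are
then summed by a geometric series, and $b^\eps\to a$ uniformly on
$[0,\infty[$.
\end{proof}

\end{document}
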